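\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\PG}{\mathrm{PG}}
\DeclareMathOperator{\dv}{div}

\title{Hyperplane covers, blocking sets, and choosability\\ over large prime fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\phi(p,n)$ be the smallest size of an irredundant cover of $\F_p^n$ by hyperplanes whose normal vectors span the space. We determine its asymptotics in every dimension: for fixed $n\geq 2$, we have $\phi(p,n)=(\frac12+o(1))pn$ as $p\to\infty$.

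In the language of finite geometry, a minimal blocking set of at most $Cp$ points in a projective space of any dimension over $\F_p$ lies in a subspace of dimension at most $2C-1$, provided $p$ is large with respect to $C$. This is an asymptotically sharp extension of Blokhuis's theorem on the plane to all dimensions. It also yields an asymptotically sharp version of the R\'edei--Megyesi theorem for vector-valued functions.

Finally, we prove the Choosability conjecture of DeVos, in its exact form, in every dimension for all sufficiently large primes.
\end{abstract}

\section{Introduction}

A cover of $\F_p^n$ by affine hyperplanes is \emph{irredundant} if none of its members can be left out. How small can such a cover be, if its normal vectors span the whole space? Szegedy \cite{Sz07} showed that this question lies behind the Alon--Jaeger--Tarsi conjecture \cite{AT89}, a weak form of the Additive Basis conjecture \cite{ALM91}, and a problem of Pyber on coset covers. Nagy, Pach and Tomon \cite{NPT21,NPT22} advanced all three problems by proving lower bounds for it. For hyperplanes through the origin, it is also a classical question about blocking sets.

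The bounds in \cite{NPT21,NPT22} come from group ring identities, and they are logarithmic in $p$. Here we obtain sharp bounds by a different route. As in \cite{ALM91}, we look for a product of linear forms that is nonzero modulo $p$-th powers. If few distinct forms are involved, we find one using the theorem of Deligne and Illusie \cite{DI87} on the de Rham complex. The covers we care about may have about $pn/2$ distinct normal vectors, and that theorem does not apply to them. We reach them by an elementary exchange argument, starting from a sample of bounded size. Our results require $p$ to be large in terms of a dimension parameter. In particular, they do not settle these problems for a fixed prime and unbounded dimension.

\subsection{Irredundant hyperplane covers}

Following \cite{NPT21}, let $\phi(p,n)$ be the minimum size of an irredundant hyperplane cover of $\F_p^n$ whose normal vectors span a space of dimension $n$. Trivially $\phi(p,n)\geq p$. It was proved in \cite{NPT21} that $\phi(p,n)=\Omega(n\log p/\log\log p)$, and this was improved to $\Omega(n\log p)$ in \cite{NPT22}. The same authors gave constructions with about $pn/2$ hyperplanes \cite{NPT}. We show that the constructions give the right answer, including the constant.

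\begin{theorem}\label{thm:cover}
Let $d\geq 2$ be an integer.
\begin{itemize}
\item[(i)] For every $\epsilon>0$ there exists $p_0=p_0(d,\epsilon)$ such that the following holds for all primes $p>p_0$ and all $n$. If the normal vectors of an irredundant hyperplane cover of $\F_p^n$ span a space of dimension at least $d$, then the cover has at least $(\frac12-\epsilon)pd$ members.
\item[(ii)] For every odd prime $p$, we have $\phi(p,d)\leq\lceil pd/2\rceil+1$, even if only hyperplanes through the origin are allowed.
\end{itemize}
In particular, $\phi(p,d)=(\frac12+o(1))pd$ as $p\to\infty$.
\end{theorem}

We expect that equality holds in (ii) for all odd primes $p$ and all $d\geq2$, but we are not able to prove this.

\subsection{Blocking sets and directions}

A \emph{blocking set} in the projective space $\PG(n,p)$ is a set of points that meets every hyperplane. By duality, minimal blocking sets are the same as irredundant covers of $\F_p^{n+1}$ by hyperplanes through the origin. The smallest ones are the lines. A celebrated theorem of Blokhuis \cite{B94} states that a blocking set in $\PG(2,p)$ containing no line has at least $3(p+1)/2$ points, and Heim \cite{He97} extended this bound to higher dimensions. These results do not distinguish between sets spanning a plane and sets spanning a larger subspace. Theorem \ref{thm:cover} shows that each further dimension costs another $p/2$ points.

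\begin{corollary}\label{cor:blocking}
For every $C\geq 1$ there exists $p_0=p_0(C)$ such that for all primes $p>p_0$ and all $n$, every minimal blocking set in $\PG(n,p)$ with at most $Cp$ points lies in a subspace of dimension at most $\lfloor 2C\rfloor-1$.
\end{corollary}

For example, a minimal blocking set with at most $1.99p$ points is planar. By Theorem \ref{thm:cover}(ii), the bound on the dimension is optimal whenever $2C$ is not an integer. It matters that the field is prime: for $q=p^e$, the $\F_p$-rational points of $\PG(e,q)$ form a minimal blocking set which spans the space and has only $(1+o(1))q$ points as $p\to\infty$.

A closely related result of R\'edei and Megyesi \cite{R70} says that a function $f:\F_p\to\F_p$ whose graph is not a line has at least $(p+3)/2$ distinct difference quotients. We prove a version for vector-valued functions.

\begin{theorem}\label{thm:redei}
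Let $d\geq1$ and $\epsilon>0$, and let $p$ be a sufficiently large prime. If the graph of $f:\F_p\to\F_p^d$ is not contained in an affine hyperplane of $\F_p^{d+1}$, then
$$\left|\left\{\frac{f(x)-f(y)}{x-y}:x\neq y\right\}\right|\geq\left(\frac12-\epsilon\right)pd.$$
The constant $\frac12$ cannot be improved for any $d$.
\end{theorem}

\subsection{Non-vanishing linear maps}

DeVos \cite{D00} calls a matrix $M\in\F_p^{n\times n}$ \emph{$(a,b)$-choosable} if, whenever we prescribe $a$ allowed values for each coordinate of $x$ and $b$ allowed values for each coordinate of $Mx$, some $x\in\F_p^n$ meets all the prescriptions. His Choosability conjecture asserts that invertible matrices are $(k+2,p-k)$-choosable for every $k$. Thus, the numbers of values forbidden for a coordinate of $x$ and for a coordinate of $Mx$ may add up to $p-2$. Nagy and Pach \cite{NP} proved for large $p$ that one value can be forbidden on each side, and in \cite{NPT22} this was raised to $p^{\alpha}$ values for any $\alpha<1/4$. These results hold for all $n$. For fixed $n$, the union bound allows a total of about $p/n$ values. We obtain the full conjectured amount.

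\begin{theorem}\label{thm:devos}
For every $n$ there exists $p_0=p_0(n)$ such that for every prime $p>p_0$, every invertible matrix in $\F_p^{n\times n}$ is $(k+2,p-k)$-choosable for all $0\leq k\leq p-2$.
\end{theorem}

One can also ask how many invertible matrices $M_1,\dots,M_s$ admit a common $x$ such that no $M_ix$ has a zero coordinate \cite{NP,NPT21}; see also \cite{J26}. For fixed $n\geq 2$, the answer is $(\frac12+o(1))p$. This and Theorem \ref{thm:devos} are both special cases of Theorem \ref{thm:several}.

\medskip

Section \ref{sect:products} states our key result on products of linear forms and proves the exchange lemma. The two parts of the key result are proved in Sections \ref{sect:few} and \ref{sect:many}. We apply it to covers, blocking sets and directions in Section \ref{sect:covers}, and to linear maps in Section \ref{sect:maps}.

\section{Products of linear forms}\label{sect:products}

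Let $V$ be the space of linear forms on $\F_p^n$, and let
$$\Lambda=\F_p[x_1,\dots,x_n]/(x_1^p,\dots,x_n^p).$$
The ideal $(x_1^p,\dots,x_n^p)$ contains the $p$-th power of every linear form, so it does not depend on the choice of coordinates. Every derivation of the polynomial ring maps this ideal into itself.

All multisets below are finite and consist of nonzero vectors. Different copies of a vector count as different members, and unions are multiset unions. For a multiset $Y\subset V$ and a subspace $G\subset V$, let $Y(G)$ be the number of members of $Y$ in $G$. For $I\subset Y$, write
$$P_{Y\setminus I}=\prod_{\ell\in Y\setminus I}\ell.$$

\begin{definition}
A multiset $Y\subset V$ is \emph{$c$-sparse} if $Y(G)\leq c\dim G$ for every subspace $G\subset V$. It is \emph{good} if it contains a basis $B$ of $V$ such that $P_{Y\setminus B}\neq0$ in $\Lambda$.
\end{definition}

All of our lower bounds and existence results follow from the next theorem.

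\begin{theorem}\label{thm:key}
Let $n$ be a positive integer, and let $Y$ be a multiset spanning $V$.
\begin{itemize}
\item[(i)] If $Y$ is $p$-sparse, has at most $K$ distinct elements, and $p$ is sufficiently large with respect to $n$ and $K$, then $Y$ is good.
\item[(ii)] If $Y$ is $(1-\epsilon)p$-sparse and $p$ is sufficiently large with respect to $n$ and $\epsilon>0$, then $Y$ is good.
\end{itemize}
\end{theorem}

We will apply it in the following form.

\begin{corollary}\label{cor:avoid}
Let $\ell_1,\dots,\ell_m\in V$ be nonzero, let $A_1,\dots,A_m\subset\F_p$, and let $Y$ consist of $|A_i|+1$ copies of $\ell_i$ for each $i\in[m]$. Suppose that one of the following holds.
\begin{itemize}
\item[(i)] $Y$ is $p$-sparse, and $p$ is sufficiently large with respect to $n$ and $m$.
\item[(ii)] $Y$ is $(1-\epsilon)p$-sparse, and $p$ is sufficiently large with respect to $n$ and $\epsilon$.
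\end{itemize}
Then there exists $x\in\F_p^n$ such that $\ell_i(x)\notin A_i$ for every $i\in[m]$.
\end{corollary}

\begin{proof}
After passing to the quotient of $\F_p^n$ by the common kernel of the forms, we may assume that they span $V$. Then $Y$ is good by Theorem \ref{thm:key}. A basis contains at most one copy of each $\ell_i$, so $\prod_i\ell_i^{|A_i|}\neq0$ in $\Lambda$. Hence the polynomial $\prod_i\prod_{a\in A_i}(\ell_i-a)$ has a monomial of top degree in which every exponent is at most $p-1$. By the Combinatorial Nullstellensatz \cite{A99}, it does not vanish identically on $\F_p^n$.
\end{proof}

The rest of this section describes two operations that preserve goodness. The first one is removing members.

\begin{lemma}\label{lemma:remove}
If $Y$ is good and $Y'\subset Y$ spans $V$, then $Y'$ is good.
\end{lemma}

\begin{proof}
It suffices to treat $Y'=Y\setminus\{v\}$. Let $B\subset Y$ be a basis with $P_{Y\setminus B}\neq0$ in $\Lambda$. If $v\notin B$, then $P_{Y'\setminus B}$ divides $P_{Y\setminus B}$. If $v\in B$, choose $u\in Y'\setminus B$ such that $B'=(B\setminus\{v\})\cup\{u\}$ is a basis. Then $P_{Y\setminus B}=uP_{Y'\setminus B'}$.
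\end{proof}

The second one is adding a member. This is possible unless there is a divisibility obstruction.

\begin{lemma}[Exchange lemma]\label{lemma:add}
Let $Y$ be good and let $v\in V$ be nonzero. Suppose that $p\nmid Y(G)$ for every subspace $G$ that contains $v$ and is spanned by members of $Y$. Then $Y\cup\{v\}$ is good.
\end{lemma}

We deduce this from a statement in linear algebra. It is a variant of the non-resonance arguments for Orlik--Solomon algebras \cite{ESV92,Yuz95}. Angle brackets denote linear span.

\begin{lemma}\label{lemma:os}
Let $F$ be a vector space over $\F_p$ of dimension $r\geq1$, let $Y\subset F$ be a multiset, and let $v\in F$ be nonzero. Suppose that $p\nmid Y(G)$ for every subspace $G\subset F$ that contains $v$ and is spanned by members of $Y$. Let $c:Y^r\to\Lambda$ be an antisymmetric function such that
\begin{itemize}
\item[(a)] $c(e_1,\dots,e_r)=0$ if $e_1,\dots,e_r$ are linearly dependent,
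\item[(b)] $\sum_{i=0}^r(-1)^ic(e_0,\dots,\widehat{e_i},\dots,e_r)=0$ for all $e_0,\dots,e_r\in Y$,
\item[(c)] $\sum_{e\in Y}c(e,J)=0$ for every $J\in Y^{r-1}$ with $v\notin\langle J\rangle$.
\end{itemize}
Then $c=0$.
\end{lemma}

\begin{proof}
We use induction on $r$. By (a) we may assume that $Y$ spans $F$, so $p\nmid|Y|$. For $J\in Y^{r-1}$, put $c'(J)=\sum_{e\in Y}c(e,J)$. Summing (b) over $e_0\in Y$ gives
\begin{equation}\label{eq:homotopy}
|Y|\cdot c(e_1,\dots,e_r)=\sum_{i=1}^r(-1)^{i-1}c'(e_1,\dots,\widehat{e_i},\dots,e_r).
\end{equation}
It is therefore enough to show that $c'=0$. We know that $c'(J)=0$ if $J$ is dependent or $v\notin\langle J\rangle$, which settles the case $r=1$. In the remaining case, $G=\langle J\rangle$ has dimension $r-1\geq1$ and contains $v$. We check that the restriction of $c'$ to $(Y\cap G)^{r-1}$ satisfies the hypotheses of the lemma in the space $G$.

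Antisymmetry and (a) are clear. Any $r$ vectors of $G$ are dependent, so (b) follows from \eqref{eq:homotopy}. For (c), let $J'\in(Y\cap G)^{r-2}$ with $v\notin\langle J'\rangle$. By antisymmetry and (a),
$$\sum_{f\in Y}c'(f,J')=\sum_{e,f\in Y}c(e,f,J')=0.$$
If $f\notin G$, then $\langle f,J'\rangle\cap G=\langle J'\rangle$, so $v\notin\langle f,J'\rangle$ and $c'(f,J')=0$. Thus the sum over $f\in Y\cap G$ is also zero, which is (c). By induction, $c'(J)=0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma:add}]
Suppose that $Y\cup\{v\}$ is not good. Define $c:Y^n\to\Lambda$ by
$$c(e_1,\dots,e_n)=\det(e_1,\dots,e_n)\,P_{Y\setminus\{e_1,\dots,e_n\}}.$$
This function is antisymmetric and satisfies (a) of Lemma \ref{lemma:os}. If $e_0,\dots,e_n$ are different members of $Y$, then (b) is obtained by multiplying Cramer's identity
$$\sum_{i=0}^n(-1)^i\det(e_0,\dots,\widehat{e_i},\dots,e_n)\,e_i=0$$
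by $P_{Y\setminus\{e_0,\dots,e_n\}}$. If a member is repeated, then (b) follows from antisymmetry and (a).

To verify (c), we may assume that $J$ is independent and $v\notin\langle J\rangle$. Then $J\cup\{v\}$ is a basis contained in $Y\cup\{v\}$, so $P_{Y\setminus J}=0$ in $\Lambda$. Let $\partial$ be the derivation with $\partial\ell=\det(\ell,J)$ for all $\ell\in V$. In $\Lambda$ we have
$$0=\partial P_{Y\setminus J}=\sum_{e\in Y\setminus J}\det(e,J)\,P_{Y\setminus(J\cup\{e\})}=\sum_{e\in Y}c(e,J).$$
Now Lemma \ref{lemma:os} gives $c=0$, so $Y$ is not good, a contradiction.
\end{proof}

\section{Multisets with few distinct elements}\label{sect:few}

In this section, we prove Theorem \ref{thm:key}(i). The coefficient of $(x_1\cdots x_n)^{p-1}$ in a product of linear forms can be viewed as a hypergeometric integral modulo $p$, as in the work of Schechtman and Varchenko \cite{SV19}. Hara \cite{H98} used the Deligne--Illusie theorem in a similar way, to prove surjectivity of the Cartier operator.

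The case $n=1$ is trivial, so let $n\geq2$ and $d=n-1$. Given a spanning set $A$ of nonzero linear forms over a field, let $U\subset\mathbb{P}^{d}$ be the complement of their hyperplanes. For $B=(b_1,\dots,b_n)\in A^n$, put
$$\omega_B=d\log\frac{b_1}{b_n}\wedge\dots\wedge d\log\frac{b_d}{b_n}.$$
In the chart $x_n=1$, we have
\begin{equation}\label{eq:omega}
\omega_B=\frac{\det(B)}{b_1\cdots b_n}\,dx_1\wedge\dots\wedge dx_d.
\end{equation}
By a \emph{compactification} of $U$ we mean a smooth projective variety $X\supset U$ such that $D=X\setminus U$ is a divisor with simple normal crossings. We write $\Omega^i(\log D)$ for the sheaf of $i$-forms on $X$ with logarithmic poles along $D$. If $u$ is a unit on $U$, then $d\log u$ is a section of $\Omega^1(\log D)$. In particular, each $\omega_B$ is a section of $\Omega^d(\log D)$.

We use two known theorems. The first one is from the paper of Esnault, Schechtman and Viehweg \cite{ESV92}.

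\begin{theorem}\label{thm:esv}
In characteristic zero, every compactification of $U$ has the following properties.
\begin{itemize}
\item[(P1)] $H^q(X,\Omega^i(\log D))=0$ for all $q>0$ and all $i$.
\item[(P2)] $H^0(X,\Omega^d(\log D))$ is spanned by the forms $\omega_B$, $B\in A^n$.
\end{itemize}
\end{theorem}

Indeed, over $\mathbb{C}$, Deligne \cite{De71} proved that $\dim H^m(U,\mathbb{C})=\sum_{i+q=m}\dim H^q(X,\Omega^i(\log D))$, and Brieskorn \cite{Br73} proved that $H^m(U,\mathbb{C})$ is spanned by $m$-fold products of the forms $d\log(a/a')$ with $a,a'\in A$. Comparing dimensions gives both properties.

The second one is due to Deligne and Illusie \cite[Section 4.2]{DI87}; see also \cite[Section 10]{EV92}.

\begin{theorem}\label{thm:di}
Let $X$ be a smooth variety over $\F_p$ of dimension less than $p$, let $D$ be a simple normal crossing divisor on $X$, and let $F:X\to X$ be the Frobenius morphism. If the pair $(X,D)$ lifts to $\Z/p^2$, then there is an isomorphism
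$$\bigoplus_i\Omega^i(\log D)[-i]\;\cong\;F_*\Omega^\bullet(\log D)$$
in the derived category of $\cO_X$-modules.
\end{theorem}

If the number of forms is bounded and $p$ is large, we can use the conclusions of both theorems at once.

\begin{lemma}\label{lemma:model}
Let $p$ be sufficiently large with respect to $n$ and $K$, and let $A$ be a spanning set of at most $K$ nonzero linear forms over $\F_p$. Then $U$ has a compactification over $\F_p$ that satisfies (P1) and (P2), and for which $(X,D)$ lifts to $\Z/p^2$.
\end{lemma}

\begin{proof}
Let $\mathcal{P}$ be the scheme over $\Z$ of $K\times n$ matrices of rank $n$ with no zero row. After repeating some forms, $A$ is an $\F_p$-point of $\mathcal{P}$. We prove by Noetherian induction that for each reduced closed subscheme $Z\subset\mathcal{P}$, the assertion holds at all $\F_p$-points of $Z$ once $p$ is large enough. We may assume that $Z$ is irreducible. If its function field has positive characteristic, then $Z$ has no $\F_p$-points for large $p$.

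Otherwise, by Hironaka's theorem \cite{Hi64}, the hyperplane complement over the function field of $Z$ has a compactification, and this satisfies (P1) and (P2) by Theorem \ref{thm:esv}. It spreads out over a dense open set $Z^\circ\subset Z$. That is, there are a smooth projective morphism $\pi:\mathcal{X}\to Z^\circ$ and a relative simple normal crossing divisor $\mathcal{D}$ such that $\mathcal{X}\setminus\mathcal{D}$ is the family of hyperplane complements. After shrinking $Z^\circ$, we may assume that $Z^\circ$ is smooth over $\Z$, that $R^q\pi_*\Omega^i_{\mathcal{X}/Z^\circ}(\log\mathcal{D})=0$ for all $q>0$ and all $i$, and that the forms $\omega_B$ generate $\pi_*\Omega^d_{\mathcal{X}/Z^\circ}(\log\mathcal{D})$. By cohomology and base change, every fiber of $\pi$ satisfies (P1) and (P2).

As $Z^\circ$ is smooth over $\Z$, each of its $\F_p$-points lifts to a $\Z/p^2$-point. Pulling back $(\mathcal{X},\mathcal{D})$ to this point lifts the corresponding fiber. The induction hypothesis takes care of $Z\setminus Z^\circ$.
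\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:key}(i)]
Since $Y$ is $p$-sparse, the matroid partition theorem \cite{E65} splits it into $p$ linearly independent sets, some possibly empty. Extend each of them to a basis by adding new copies of members of $Y$. By Lemma \ref{lemma:remove}, it is enough to prove that the enlarged multiset is good. So we may assume that $Y=B_1\cup\dots\cup B_p$ is a union of $p$ bases, and we choose coordinates so that $B_1=(x_1,\dots,x_n)$. Let $A$ be the set of distinct elements of $Y$, and let $(X,D)$ be given by Lemma \ref{lemma:model}. We also assume that $p>d$.

For $k\in[p]$, put $\Delta_k=\dv(\omega_{B_k})+D$. This divisor is effective, because $\omega_{B_k}$ has at most logarithmic poles. By \eqref{eq:omega}, the rational function
$$\varphi=\prod_{k=1}^p\frac{\omega_{B_1}}{\omega_{B_k}}$$
is a nonzero constant times $(x_1\cdots x_n)^{-p}\prod_{\ell\in Y}\ell$. In particular, it is a unit on $U$. Moreover,
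$$\dv\varphi=p\Delta_1-\sum_{k=1}^p\Delta_k\leq p\Delta_1.$$
Therefore we have an inclusion
$$\cK:=\Omega^\bullet(\log D)(-p\Delta_1)\;\subset\;\cK':=\varphi\cdot\Omega^\bullet(\log D)$$
of sheaves of rational differential forms. Both are closed under the exterior derivative: $\cK$ because $p$-th powers have derivative zero, and $\cK'$ because $d\log\varphi$ is a logarithmic form. At the generic point of $X$, both have the same stalk, namely the de Rham complex $\Omega^\bullet_{\F_p(X)}$ of the function field.

Tensor the isomorphism of Theorem \ref{thm:di} with $\cO_X(-\Delta_1)$. By the projection formula,
$$F_*\cK\;\cong\;\bigoplus_i\Omega^i(\log D)(-\Delta_1)[-i].$$
The line bundle $\Omega^d(\log D)(-\Delta_1)$ has the nonzero global section $\omega_{B_1}$. This section gives a class $\xi$ in the hypercohomology group $\mathbb{H}^d(X,\cK)$ whose image in $H^d(\Omega^\bullet_{\F_p(X)})$ is nonzero.

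Now consider the image of $\xi$ in $\mathbb{H}^d(X,\cK')$. The terms of $\cK'$ are isomorphic to the sheaves $\Omega^i(\log D)$, so by (P1) they have no higher cohomology. Hence this image is represented by a global form $\varphi\eta$ with $\eta\in H^0(X,\Omega^d(\log D))$. Restricting to the generic point, we see that $\varphi\eta$ is not the derivative of a rational form. By (P2), there is a basis $B\subset Y$ such that $\varphi\omega_B$ is not the derivative of a rational form either.

In the chart $x_n=1$, the form $\varphi\omega_B$ is a constant times
$$\frac{P_{Y\setminus B}}{(x_1\cdots x_d)^p}\,dx_1\wedge\dots\wedge dx_d.$$
A monomial $x^\alpha$ of $P_{Y\setminus B}$ contributes an exact form unless $\alpha_j\equiv-1\pmod p$ for all $j\leq d$. So $P_{Y\setminus B}$ has a monomial satisfying these congruences. As $P_{Y\setminus B}$ is homogeneous of degree $(p-1)n$, this monomial also satisfies $\alpha_n\equiv-1\pmod p$, and then it must be $(x_1\cdots x_n)^{p-1}$. Thus $P_{Y\setminus B}\neq0$ in $\Lambda$.
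\end{proof}

\section{Arbitrary multisets}\label{sect:many}

In this section, we prove Theorem \ref{thm:key}(ii). We start from many copies of a bounded sample of $Y$, which form a good multiset by part (i). Then we exchange these copies for the members of $Y$, one at a time. The exchange lemma allows this as long as the number of members in a subspace is never a positive multiple of $p$.

The number of subspaces grows with $p$, so this is not automatic. The next lemma shows that a slight rescaling moves all the counts away from the positive multiples of $p$ simultaneously.

\begin{lemma}\label{lemma:gap}
For every $n$ and $0<\epsilon\leq1/2$ there exists $\delta>0$ with the following property. For every prime $p$ and every multiset $Y\subset V$ with $|Y|\leq pn$, there exists $t\in[1,1+\epsilon]$ such that
$$|t\,Y(G)-jp|\geq\delta p$$
for all subspaces $G\subset V$ and all integers $j\geq1$.
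\end{lemma}

\begin{proof}
Write $w(G)=Y(G)/p$. Set $\epsilon_1=1/(6n)$, and for $k\in[n]$ define
$$N_k=(n/\epsilon_k)^k,\qquad\epsilon_{k+1}=\frac{\epsilon}{50n^3N_k}.$$
The sequence $\epsilon_k$ is decreasing. We show that $\delta=\epsilon_{n+1}$ works.

Call a $k$-dimensional subspace $G$ \emph{essential} if $w(G)-w(G')\geq\epsilon_k$ for every proper subspace $G'\subset G$. The zero subspace is essential by convention. If $k\geq1$, an essential subspace of dimension $k$ is spanned by at least $(\epsilon_kp)^k$ ordered $k$-tuples of members of $Y$. There are at most $(pn)^k$ tuples in total, so there are at most $N_k$ such subspaces.

If a subspace of dimension $i$ is not essential, we can pass to a proper subspace and decrease $w$ by less than $\epsilon_i$. Repeating this, we find in every subspace $G$ an essential subspace $G_0$, of some dimension $k$, with
$$0\leq w(G)-w(G_0)\leq n\epsilon_{k+1}.$$
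Suppose that $t\in[1,1+\epsilon]$ violates the assertion for $G$ and $j$. Then
\begin{equation}\label{eq:bad}
|t\,w(G_0)-j|<\delta+2n\epsilon_{k+1}\leq3n\epsilon_{k+1}\leq\tfrac12.
\end{equation}
This forces $w(G_0)\geq1/4$, so $k\geq1$. It also forces $j\leq2n$. For given $G_0$ and $j$, the numbers $t$ satisfying \eqref{eq:bad} thus lie in an interval of length at most $24n\epsilon_{k+1}$. The total length of all these intervals is at most
$$\sum_{k=1}^nN_k\cdot2n\cdot24n\epsilon_{k+1}<\epsilon.$$
Hence some $t\in[1,1+\epsilon]$ lies in none of them.
\end{proof}

We also need two standard facts about sampling.

\begin{lemma}\label{lemma:sample}
For every $n$ and $\gamma>0$ there exists $K$ such that the following holds for all sufficiently large $p$. Let $Y\subset V$ be a multiset of size $N$, where $1\leq N\leq pn$.
\begin{itemize}
\item[(i)] There is an infinite sequence of members of $Y$, periodic with period $K$, such that the multiset $R_u$ of its first $u$ terms satisfies $|R_u(G)-uY(G)/N|\leq\gamma u+K$ for all $u$ and all subspaces $G$.
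\item[(ii)] There is an ordering of $Y$ such that the multiset $Y_s$ of its first $s$ members satisfies $|Y_s(G)-sY(G)/N|\leq\gamma p$ for all $s\leq N$ and all subspaces $G$.
\end{itemize}
\end{lemma}

\begin{proof}
Among any $n+1$ vectors of $V$, one lies in the span of the others. So the family of subspaces has VC-dimension at most $n$. By the theorem of Vapnik and Chervonenkis \cite{VC71}, there is $K=K(n,\gamma)$ and a list of $K$ members of $Y$, with repetitions allowed, in which the proportion of every subspace $G$ is within $\gamma$ of $Y(G)/N$. Repeating this list periodically proves (i).

For (ii), take a uniformly random ordering. By Hoeffding's inequality for sampling without replacement \cite{Ho63}, a given pair $(s,G)$ fails with probability at most $2e^{-2\gamma^2p/n}$. There are at most $pn\cdot p^{n^2}$ pairs with $s\geq 1$, so the union bound applies for large $p$.
\end{proof}

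\begin{proof}[Proof of Theorem \ref{thm:key}(ii)]
We may assume that $\epsilon\leq1/2$. Let $N=|Y|$, so $N\leq(1-\epsilon)pn$. Take $\delta$ and $t$ from Lemma \ref{lemma:gap}, and set
$$\rho=\min\{\delta,\epsilon^2\},\qquad\gamma=\frac{\rho}{2n+2},\qquad T=\lfloor tN\rfloor.$$
Then $N\leq T\leq pn$. Let $K$, $R_u$ and $Y_s$ be given by Lemma \ref{lemma:sample}, and note that $\rho$, $\gamma$ and $K$ depend only on $n$ and $\epsilon$. Fix a basis $B_0$ of $V$, and consider the spanning multisets
$$Z_{s,u}=B_0\cup Y_s\cup R_u.$$
If $s+u\in\{T-1,T\}$, then $|s+u-tN|\leq2$. So for large $p$, every subspace $G$ satisfies
\begin{equation}\label{eq:close}
|Z_{s,u}(G)-t\,Y(G)|\leq n+\gamma p+(\gamma pn+K)+2<\rho p.
\end{equation}
We prove by induction on $s$ that $Z_{s,T-s}$ is good for $0\leq s\leq N$.

The multiset $Z_{0,T}$ has at most $K+n$ distinct elements. It is $p$-sparse, since by \eqref{eq:close} every nonzero subspace $G$ satisfies
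$$Z_{0,T}(G)\leq(1+\epsilon)(1-\epsilon)p\dim G+\epsilon^2p\leq p\dim G.$$
Thus $Z_{0,T}$ is good by Theorem \ref{thm:key}(i).

Suppose that $s<N$ and $Z_{s,T-s}$ is good. By Lemma \ref{lemma:remove}, so is $Z=Z_{s,T-s-1}$. By \eqref{eq:close} and the choice of $t$, none of the numbers $Z(G)$ is a positive multiple of $p$. Also, $Z(G)>0$ if $G$ is a nonzero subspace spanned by members of $Z$. Therefore Lemma \ref{lemma:add} lets us add any nonzero vector to $Z$. Adding the next member of $Y$ shows that $Z_{s+1,T-s-1}$ is good.

Finally, $Z_{N,T-N}$ contains $Y$, so $Y$ is good by Lemma \ref{lemma:remove}.
\end{proof}

\section{Hyperplane covers}\label{sect:covers}

We now prove Theorem \ref{thm:cover} and its consequences. Corollary \ref{cor:avoid} shows that the normal vectors of any cover are dense in some subspace. Irredundancy lets us enlarge this subspace, as in the proof of Tarsi's lemma on minimal unsatisfiable formulas \cite{AL86}.

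\begin{proof}[Proof of Theorem \ref{thm:cover}(i)]
Let the hyperplanes be $\{x:\ell_i(x)=b_i\}$ for $i\in[N]$, and let $L$ be the multiset of the forms $\ell_i$. After passing to a quotient of $\F_p^n$, we may assume that $L$ spans $V$ and $n\geq d$. We may also assume that $\epsilon<1/2$. Put $c=(\frac12-\epsilon)p$, and fix a subspace $G_0\subset V$ of codimension $d$. Among the subspaces $G\supset G_0$ satisfying
$$L(G)-L(G_0)\geq c(\dim G-\dim G_0),$$
choose one of maximum dimension. If $G=V$, then $N\geq cd$ and we are done. So suppose that $G\neq V$. By maximality, every subspace $G'\supset G$ satisfies
\begin{equation}\label{eq:quotient}
L(G')-L(G)\leq c(\dim G'-\dim G).
\end{equation}

The hyperplanes with $\ell_i\in G$ form a proper subfamily of the cover, so they miss some point $z$. Let $W\subset\F_p^n$ be the common kernel of the forms in $G$. Then $1\leq\dim W\leq d$, and this subfamily misses all of $z+W$. The forms $\ell_i\notin G$ restrict to nonzero forms on $W$. The space of linear forms on $W$ is $V/G$, so by \eqref{eq:quotient} these restrictions form a $c$-sparse multiset. Taking two copies of each gives a $(1-2\epsilon)p$-sparse multiset.

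Apply Corollary \ref{cor:avoid}(ii) on $W$ with $A_i=\{b_i-\ell_i(z)\}$. We obtain $y\in W$ such that $\ell_i(z+y)\neq b_i$ for all $\ell_i\notin G$. Then $z+y$ is not covered, a contradiction.
\end{proof}

For the upper bound, we glue small covers along one hyperplane. Similar constructions appear in \cite{LR05,NPT}. A \emph{private point} of a hyperplane in a cover is a point that lies on no other member.

\begin{proof}[Proof of Theorem \ref{thm:cover}(ii)]
The plane $\F_p^2$ is irredundantly covered by its $p+1$ lines through the origin. The space $\F_p^3$ is covered by the $3(p+1)/2$ planes
$$x=0,\quad y=0,\quad z=0,\qquad x=ay,\quad y=az,\quad z=ax,$$
where $a$ runs over the nonzero squares. Indeed, among three nonzero elements, two have a square ratio. If $\nu$ is a non-square, then $(0,1,\nu)$ is a private point of $x=0$, and $(a,1,\nu)$ is a private point of $x=ay$. By cyclic symmetry, this cover is irredundant too.

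Write $\F_p^d=W_1\oplus\dots\oplus W_m$, where every summand has dimension $2$, except for one of dimension $3$ if $d$ is odd. Take the above cover on each $W_i$, and view its members as hyperplanes of $\F_p^d$. Let $u_i$ be the first coordinate on $W_i$. Remove the $m$ hyperplanes $u_i=0$, and add the single hyperplane $u_1+\dots+u_m=0$. We get $\lceil pd/2\rceil+1$ hyperplanes, and their normal vectors span the space. They form a cover, since a point that avoids all the retained hyperplanes has $u_1=\dots=u_m=0$.

Let $z_i\in W_i$ be a private point of $u_i=0$ in the cover of $W_i$. Then $(z_1,\dots,z_m)$ is a private point of the new hyperplane. For a retained hyperplane $H$ coming from $W_i$, replace $z_i$ by a private point of $H$ in $W_i$. This makes $u_1+\dots+u_m$ nonzero, so we get a private point of $H$. Hence the cover is irredundant.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:blocking}]
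The points of a minimal blocking set are the normal vectors of an irredundant cover of $\F_p^{n+1}$. Apply Theorem \ref{thm:cover}(i) with $d=\lfloor2C\rfloor+1$ and with $\epsilon$ so small that $(\frac12-\epsilon)d>C$. It shows that these vectors span a linear space of dimension at most $\lfloor2C\rfloor$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:redei}]
Let $S\subset\F_p^d$ be the set of difference quotients of $f$. Write the points of $\F_p^{d+2}$ as $(a,b,c)$ with $a,b\in\F_p$ and $c\in\F_p^d$, and consider the hyperplanes
$$H_x:\ a+bx+c\cdot f(x)=0\quad(x\in\F_p),\qquad\qquad H'_s:\ b+c\cdot s=0\quad(s\in S).$$
If $(a,b,c)$ lies on no $H'_s$, then the map $x\mapsto bx+c\cdot f(x)$ is injective, so it takes the value $-a$. Thus these hyperplanes cover $\F_p^{d+2}$. The point $(-x,1,0)$ lies only on $H_x$, so an irredundant subcover contains every $H_x$. By our assumption on the graph of $f$, the normal vectors $(1,x,f(x))$ span $\F_p^{d+2}$. Theorem \ref{thm:cover}(i) now gives $p+|S|\geq(\frac12-o(1))p(d+2)$, which is the desired bound.

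To see that the constant is optimal, let $p\equiv1\pmod{d+1}$, and let $C_0,\dots,C_d$ be the cosets of the subgroup of index $d+1$ in $\F_p^*$. Let $e_1,\dots,e_d$ be the standard basis of $\F_p^d$, and let $e_0=0$. Define $f(0)=0$ and $f(x)=xe_i$ for $x\in C_i$. The graph of $f$ contains the origin and spans $\F_p^{d+1}$, so it lies in no affine hyperplane. Two points of $C_i\cup\{0\}$ have difference quotient $e_i$. For $x\in C_i$ and $y\in C_j$ with $i<j$, the quotient depends only on $i$, $j$ and $x/y$. Therefore
$$|S|\leq d+1+\binom{d+1}{2}\frac{p-1}{d+1}=\frac{d(p+1)}{2}+1.\qedhere$$
\end{proof}

\section{Non-vanishing linear maps}\label{sect:maps}

We end with a choosability theorem for several matrices, which contains Theorem \ref{thm:devos}.

\begin{theorem}\label{thm:several}
Let $M_1,\dots,M_s\in\F_p^{n\times n}$ be invertible, and let $a_1,\dots,a_s$ be nonnegative integers. Suppose that one of the following holds.
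\begin{itemize}
\item[(i)] $\sum_{i=1}^s(a_i+1)\leq p$, and $p$ is sufficiently large with respect to $n$ and $s$.
\item[(ii)] $\sum_{i=1}^s(a_i+1)\leq(1-\epsilon)p$, and $p$ is sufficiently large with respect to $n$ and $\epsilon>0$.
\end{itemize}
Then for any sets $A_{i,j}\subset\F_p$ of size $a_i$, where $(i,j)\in[s]\times[n]$, there exists $x\in\F_p^n$ such that $(M_ix)(j)\notin A_{i,j}$ for all $(i,j)$.
\end{theorem}

\begin{proof}
Let $Y$ consist of $a_i+1$ copies of each row of $M_i$, for $i\in[s]$. Then $Y$ is a union of $\sum_i(a_i+1)$ bases, so it is $\sum_i(a_i+1)$-sparse. Apply Corollary \ref{cor:avoid} to the $sn$ rows.
\end{proof}

Taking $a_1=\dots=a_s=1$ in (ii) shows that for any $(\frac12-o(1))p$ invertible matrices, there is an $x$ such that no $M_ix$ has a zero coordinate. For $n\geq2$ and odd $p$, this fails with $(p+1)/2$ matrices. Indeed, split $p+1$ pairwise non-proportional forms in $x_1,x_2$ into pairs, and complete each pair to a basis with $x_3,\dots,x_n$. At every point, one of these $p+1$ forms vanishes.

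\begin{proof}[Proof of Theorem \ref{thm:devos}]
Let $M$ be invertible. Apply Theorem \ref{thm:several}(i) with $s=2$, $M_1=I$, $M_2=M$, $a_1=p-k-2$ and $a_2=k$, taking the sets $A_{i,j}$ to be the complements of the sets of allowed values. Here $(a_1+1)+(a_2+1)=p$, and the threshold for $p$ depends only on $n$.
\end{proof}

\end{document}
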